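\documentclass[twocolumn,pra,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CKG}{\mathrm{CKG}}

\begin{document}
\title{Exact quantum series expansion Monte Carlo at optimal query cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Monte Carlo update for quantum computers is constructed that preserves the thermal state of an arbitrary Hamiltonian exactly. It samples a series with nonnegative terms, and uses no cutoff, Trotter step or estimated weight. Let $\lambda$ be the sum of the absolute Pauli coefficients of the Hamiltonian. On every input, the update makes an expected $\cO(\beta\lambda\log\beta\lambda)$ calls to a block encoding, and it is shown that this cost is optimal for exact black-box updates. The gap of the update is at least a constant times that of the Chen--Kastoryano--Gily\'en Gibbs sampler. General observables can be measured without bias, at the same cost, along a single trajectory.
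\end{abstract}

\maketitle

\section{Introduction}

The Stochastic Series Expansion (SSE) \cite{Sandvik} is valued among Quantum Monte Carlo methods because its only error is statistical. It samples the Taylor series of $e^{-\beta H}$, and it becomes inefficient when the terms have mixed signs \cite{Troyer}. Tan, Bowmick and Sengupta \cite{Tan} proposed running SSE on a quantum computer, with the aim of obtaining an update that is sign free, exact and of polynomial cost for every Hamiltonian. They shift each term of $H$ by a constant proportional to the cutoff of the series, and estimate each weight from measurements. Ng and Yang \cite{Ng} have since shown that this shift pushes the expansion order beyond the cutoff. For noncommuting terms, the method therefore only mitigates the sign problem.

Quantum Gibbs samplers \cite{Temme,Moussa,CKBG,CKG,DLL,GCDK} avoid signs by keeping the state of the Markov chain in a quantum register. The strongest general results, beginning with that of Chen, Kastoryano and Gily\'en (CKG) \cite{CKG}, define an ideal dynamics that fixes the thermal state exactly. A circuit then approximates this dynamics to error $\epsilon$, at a cost that is multiplied by powers of $\log(1/\epsilon)$. The same is true of recent measurements that preserve the thermal state \cite{JLL,CJLY,CG}. In each case, the circuit that is actually run has a systematic error. In this article, we remove that error and determine the cost of doing so.

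First, we give an update whose implemented channel fixes the thermal state exactly, for any Hamiltonian at any positive temperature. It has no precision parameter. Its expected cost is $\cO(B\log B)$ calls to a block encoding of $H$, where $B$ is of the order of $\beta$ times the normalization of the encoding. For a lattice of $N$ spins at fixed temperature, $B=\cO(N)$. The main step is an exact way of undoing a rejected move in a constant expected number of rounds.

Second, exactness does not slow the chain down. Its gap is at least a constant times that of the CKG sampler, so gap bounds for that sampler carry over. The same technique measures general observables without bias and leaves the thermal state in place.

Third, the cost is optimal, including the logarithm. Every exact black-box update that flips a free spin with constant probability needs $\Omega(B\log B)$ calls on average.

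We begin by fixing the model and stating the main theorem. We then describe two subroutines, use them to sample the series, and assemble the Metropolis update. Convergence, observables and the lower bound are treated next. We end with a comparison to earlier methods and an example. Technical proofs are in the Appendices.

\section{Preliminaries}

Consider a Hamiltonian $H=\sum_b h_bP_b$ on $N$ qubits, where the $P_b$ are Pauli strings, and let $\lambda=\sum_b|h_b|$. We define
\begin{align}
E=\beta H,\qquad \rho=e^{-E}/Z,\qquad Z=\Tr\,e^{-E},
\end{align}
and $B=\max(2,\lceil2\beta\lambda\rceil)$. The eigenvalues $E_i$ of $E$ lie in $[-B/2,B/2]$. The eigenvalues of $\rho$ are $p_i=e^{-E_i}/Z\geq2^{-N}e^{-B}$. Matrix elements $X_{ij}$ refer to an eigenbasis of $E$.

The Hamiltonian is accessed only through a block encoding, which is a unitary $U$ on the system and an ancilla register with
\begin{align}
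U=U^\dagger,\qquad \bra0U\ket0=E/B. \label{eq:block}
\end{align}
To build $U$, pad $H$ with cancelling multiples of $\openone$ and $-\openone$ until its absolute coefficients sum to $B/\beta$. Then prepare $\sum_b\sqrt{\beta|h_b|/B}\,\ket b$, apply $\mathrm{sgn}(h_b)P_b$ controlled on $b$, and undo the preparation \cite{LC}. A \emph{call} is one use of $U$ or controlled $U$. Our results hold for any $U$ that obeys Eq.~\eqref{eq:block} with $\|E\|\leq B/2$. As in Ref.~\cite{Tan}, rotation angles and classical probabilities are treated as exact.

Let $\Phi$ be a channel with Kraus operators $L_k$ and $\Phi(\rho)=\rho$. Write $\|X\|_\rho=\|X\rho^{1/2}\|_2$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For Hermitian $X$, the Dirichlet form is
\begin{align}
\cE(X)&=\|X\|_\rho^2-\mathrm{Re}\,\Tr[\rho X\Phi^\dagger(X)]\notag\\
&=\frac12\sum_k\|[X,L_k]\|_\rho^2. \label{eq:dirichlet}
\end{align}
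The second line follows by expanding the commutators and using $\sum_kL_k^\dagger L_k=\openone$ and $\Phi(\rho)=\rho$. The \emph{gap} $\gamma$ is the minimum of $\cE(X)/\|X\|_\rho^2$ over Hermitian $X\neq0$ with $\Tr\rho X=0$.

Moves are proposed from a finite set of Hermitian unitaries $C_a$, such as the single-site Pauli matrices. We write $\gamma_{\CKG}$ for the spectral gap of the CKG generator with Metropolis weight and jumps $C_a$, averaged over $a$ (see Appendix~\ref{app:ckg}). An observable $O$ with $\|O\|\leq1$ is given by a \emph{test}, which is a circuit whose outcomes $\pm1$ have POVM elements $(\openone\pm O)/2$. The symbol $\lesssim$ hides absolute constants.

\begin{theorem}\label{thm:main}
There is an update that halts with probability one and whose channel $\Phi$ has the following properties.
\begin{enumerate}
\item[(i)] It is exact: $\Phi(\rho)=\rho$.
\item[(ii)] On every input state, it uses an expected $\cO(B\log B)$ calls and $\cO(1)$ applications of the $C_a$.
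\item[(iii)] Its gap satisfies $\gamma\gtrsim\min(1,\gamma_{\CKG})$. For every state $\tau$,
\begin{align}
\|\Phi^t(\tau)-\rho\|_1^2\leq2^Ne^{B}(1-\gamma)^{t}. \label{eq:mixing}
\end{align}
\item[(iv)] A single trajectory, started in any state and interleaved with measurements, estimates $\Tr\rho O$ to root mean square error $\epsilon$ using an expected
\begin{align}
\cO\big(\gamma^{-1}(N+B+\epsilon^{-2})\,B\log B\big)
\end{align}
calls. Only the length of the run depends on $\epsilon$ and $\gamma$.
\end{enumerate}
\end{theorem}

\section{Filtering and repair on a quantum computer}\label{sec:tools}

Our first subroutine applies polynomials of $E$ with no error. It is a known vector form of quantum signal processing \cite{LC,Haah,Laneve}, and a short proof is included in Appendix~\ref{app:poly}.

\begin{lemma}[Filtering]\label{lem:filter}
Let $F_1,\ldots,F_m$ be complex polynomials of degree at most $d$, with $\sum_j|F_j|^2\leq1$ on $[-B,B]$. There is a circuit with $\cO(d)$ calls, followed by a measurement with outcomes $0,\ldots,m$, such that outcome $j\geq1$ applies $F_j(E)$ and leaves the ancillas in a known basis state.
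\end{lemma}

We refer to outcome $0$ as failure. The filters that we need are smooth energy thresholds. For integers $u$ with $|u|\leq B$, let
\begin{align}
\phi_u(y)=\min\big(1,e^{-2(y-u)}\big).
\end{align}
The exponent is chosen so that, for all real $y$,
\begin{align}
\sum_ue^{y-u}\phi_u(y)=\sum_ue^{-|y-u|}\leq3. \label{eq:sum}
\end{align}
A polynomial only has to follow $\phi_u$ within a constant factor, but it must do so throughout the exponential tail. Appendix~\ref{app:poly} constructs one.

\begin{lemma}[Thresholds]\label{lem:threshold}
There are real polynomials $K_u$ of degree $\cO(B\log B)$ with $\phi_u/4\leq K_u\leq\phi_u$ on $[-B,B]$, such that $\ln K_u$ is $3$-Lipschitz on $[-B/2,B/2]$.
\end{lemma}

When no argument is shown, such functions are evaluated at the operator $E$.

A failed filter leaves the system entangled with the ancillas. Our second subroutine returns it to the system register. Suppose that a circuit $V$ acts on the system and on ancillas in state $\ket0$, and that a measurement then gives the outcome with projector $\Pi$. We call $J=\Pi V\ket0$ a \emph{branch}. It takes a system state $\tau$ to $J\tau J^\dagger$.

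\begin{lemma}[Repair]\label{lem:repair}
Let $J$ be a branch, and let $K$ be either $\openone$ or a positive definite filter from Lemma~\ref{lem:filter}. There is a procedure $\mathcal R$, run after $J$, that halts with probability one and outputs a state of the system alone. It has the following properties.
\begin{enumerate}
\item[(a)] $\mathcal R(JK^2J^\dagger)=KJ^\dagger JK$.
\item[(b)] For any input $\tau$, the expected number of uses of $V$, the filter circuit and their inverses is $\cO(\Tr[\tau K^{-1}])$. Here the count is zero when the branch does not occur.
\item[(c)] If $K=\openone$, the Kraus operators of $\tau\mapsto\mathcal R(J\tau J^\dagger)$ are functions of $J^\dagger J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the singular value decomposition
\begin{align}
S=KJ^\dagger=\sum_is_i\ket{w_i}\bra{v_i},\qquad 0<s_i\leq1.
\end{align}
Since $K$ is invertible, the $\ket{v_i}$ span the range of $J$. Running $V^\dagger$ and then the filter gives a block encoding of $S$. We let $\mathcal R$ be amplitude amplification on this encoding, continued until it succeeds. Appendix~\ref{app:aa} shows that each record $\omega$ of the procedure has a Kraus operator
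\begin{align}
R_\omega=\sum_if_\omega(s_i)\ket{w_i}\bra{v_i} \label{eq:kraus}
\end{align}
with $f_\omega$ real, and a cost $n_\omega$, where for $0<s\leq1$
\begin{align}
\sum_\omega f_\omega(s)^2=1,\qquad\sum_\omega n_\omega f_\omega(s)^2\lesssim1/s. \label{eq:aa}
\end{align}
Hence $\mathcal R$ halts with probability one and maps $S^\dagger S$ to $SS^\dagger$, which is (a). If $K=\openone$, then $R_\omega J=\sum_is_if_\omega(s_i)\ket{w_i}\bra{w_i}$ and $J^\dagger J=\sum_is_i^2\ket{w_i}\bra{w_i}$, which gives (c).

By Eq.~\eqref{eq:aa}, the expected cost is $\cO(\Tr\,\tau Y)$, where
\begin{align}
Y=J^\dagger(JK^2J^\dagger)^{-1/2}J
\end{align}
and the inverse is taken on the range of $J$. We have $YK^2Y=J^\dagger J\leq\openone$, so $\|KY\|\leq1$. The Hermitian matrix $K^{1/2}YK^{1/2}$ is similar to $KY$, so its eigenvalues are at most $1$. Therefore $Y\leq K^{-1}$, which proves (b).
\end{proof}

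Rewinding a measurement goes back to Marriott and Watrous \cite{MW}, and Temme \emph{et al.}\ \cite{Temme} used it for Metropolis rejections. The map $\ket{v_i}\mapsto\ket{w_i}$ is a singular vector transformation \cite{GSLW}, and variable-time versions of it are used for state repair in cryptography \cite{repair}. Property (a) plays the role of the rejection operator of Ref.~\cite{GCDK}. Amplitude amplification was applied to the accepted branch of quantum Metropolis in Ref.~\cite{ORR}. For our purposes, the important point is that (a) is an identity and that (b) involves only the first power of $K^{-1}$.

\section{Sampling the series without a cutoff}\label{sec:series}

We first consider operations that commute with the Hamiltonian. Our goal is a measurement, the \emph{threshold draw}, that either fails or returns an integer $u$ with POVM element
\begin{align}
g_u=\tfrac18e^{E-u}K_u^2. \label{eq:gu}
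\end{align}
All of its Kraus operators will be functions of $E$. Outcome $u$ then maps the thermal state to
\begin{align}
g_u\rho=\frac{e^{-u}}{8Z}K_u^2. \label{eq:slice}
\end{align}
The Boltzmann factor has cancelled, and what remains is the square of a polynomial. The variable $u$ is analogous to the height in classical slice sampling \cite{Neal}.

The factor $e^E$ is produced by a stochastic series expansion, in the manner of a Bernoulli factory \cite{NP}. Let $M=11B$ and
\begin{align}
T(y)=e^{-B/2}\sum_{n=0}^M\frac{1}{n!}\Big(\frac{B+y}{2}\Big)^n.
\end{align}
For $|y|\leq B$, the quantity $e^{-y/2}T(y)$ is the probability that a Poisson variable of mean $(B+y)/2$ is at most $M$. Markov's inequality and termwise differentiation give
\begin{align}
\tfrac12e^{y/2}\leq T(y)\leq e^{y/2},\qquad0\leq T'/T\leq\tfrac12. \label{eq:T}
\end{align}
Squaring the full and the truncated series, and subtracting, we obtain the identity
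\begin{align}
e^{y}=T(y)^2+e^{-B}\sum_{n>M}c_n\frac{(B+y)^n}{n!}. \label{eq:series}
\end{align}
Here $c_n\in[0,1]$ is the sum of $2^{-n}\binom nk$ over those $k$ with $\max(k,n-k)>M$. Every term is nonnegative, and the shift $B$ does not depend on $n$. The order $M$ only separates the terms that are summed coherently from those that are sampled.

For the first term we use the polynomials
\begin{align}
G_u=\tfrac12e^{-u/2}\,TK_u .
\end{align}
Equations~\eqref{eq:sum} and \eqref{eq:T} give $\sum_uG_u^2\leq3/4$ on $[-B,B]$, so Lemma~\ref{lem:filter} applies to the whole family.

For the other terms we use a \emph{coin}, which is a Hadamard test of $U$ with its ancilla in $\ket0$. The coin succeeds with POVM element $(B+E)/2B$. Either outcome is repaired with $K=\openone$. By Lemma~\ref{lem:repair}, a coin takes $\cO(1)$ calls on average and its Kraus operators are functions of $E$. We also define
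\begin{align}
q_{u,n}=\tfrac18e^{-u-B}c_n\frac{(2B)^n}{n!},\qquad n>M.
\end{align}
Since $(2B)^n/n!\leq(2eB/n)^n\leq2^{-n}$ and $\sum_ue^{-u-B}<2$, we have $\sum_uq_{u,n}\leq2^{-n-2}$.

The threshold draw chooses one of three alternatives.
\begin{enumerate}
\item With probability $1/2$, apply the filter family $(G_u)$. If it succeeds, return its outcome $u$.
\item With probability $q_{u,n}$, apply the filter $K_u$ and a string of $n$ coins. If all succeed, return $u$.
\item With the remaining probability, do nothing.
\end{enumerate}
The draw fails whenever no $u$ is returned. Failed filters are repaired with $K=\openone$, so every Kraus operator is a function of $E$ by Lemma~\ref{lem:repair}(c). The POVM element of outcome $u$ is
\begin{align}
\tfrac12G_u^2+\sum_{n>M}q_{u,n}K_u^2\Big(\frac{B+E}{2B}\Big)^n,
\end{align}
which equals $g_u$ by Eq.~\eqref{eq:series}. Because $\sum_{u,n}nq_{u,n}\leq1$, a draw takes an expected $\cO(B\log B)$ calls on every input.

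\section{Applying the Metropolis method to general Hamiltonians}\label{sec:metropolis}

We now add moves that do not commute with $H$. A \emph{Metropolis move} has three steps.
\begin{enumerate}
\item Make a threshold draw, and stop if it fails.
\item Given $u$, choose $a$ uniformly and apply $C=C_a$, followed by the filter $K_u$. If the filter succeeds, the move is accepted.
\item If the filter fails, repair this branch with $K=K_u$.
\end{enumerate}
No weight or acceptance ratio is computed at any point.

By Eq.~\eqref{eq:slice}, a thermal input enters step 2 in a state proportional to $K_u^2$. The accepted branch has Kraus operator $K_uC$, so the rejected branch satisfies $J^\dagger J=\openone-CK_u^2C$. By Lemma~\ref{lem:repair}(a), the two branches together map $K_u^2$ to
\begin{align}
K_uCK_u^2CK_u+K_u(\openone-CK_u^2C)K_u=K_u^2. \label{eq:balance}
\end{align}
Let $g=\sum_ug_u$. The total output is $\sum_ug_u\rho+(\openone-g)\rho=\rho$.

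For the cost, take any input $\tau$, and let $\tau_u$ be the unnormalized state after outcome $u$. The Kraus operators of the draw commute with $K_u$. By Lemma~\ref{lem:repair}(b) and Eq.~\eqref{eq:sum}, the expected number of filter uses in step 3 is at most a constant times
\begin{align}
\sum_u\Tr[\tau_uK_u^{-1}]=\frac18\Tr\Big[\tau\sum_ue^{E-u}K_u\Big]\leq\frac38. \label{eq:cost}
\end{align}
The quadratic speedup of amplitude amplification is essential to this bound. With $K_u^{-2}$ in place of $K_u^{-1}$, the sum would be $\sum_ue^{E-u}$, which is exponentially large in $B$.

We also use a \emph{dephasing move}. It draws $x$ uniformly from $[0,1]$, applies the filter
\begin{align}
F_x(y)=\frac12\sum_{n=0}^M\frac{(ixy)^n}{n!},
\end{align}
and repairs a failure with $K=\openone$. On $[-B,B]$, the remainder $e^{ixy}-2F_x(y)$ and its $y$ derivative are bounded by $B^M/M!\leq2^{-M}$. In particular $|F_x|\leq1$. The Kraus operators are functions of $E$, so this move also fixes $\rho$ exactly. It takes $\cO(B)$ calls on average.

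The update $\Phi$ makes a Metropolis move with probability $1/4$, makes a dephasing move with probability $1/4$, and otherwise does nothing. Parts (i) and (ii) of Theorem~\ref{thm:main} follow from Eqs.~\eqref{eq:balance} and \eqref{eq:cost}.

\section{Rate of convergence}\label{sec:gap}

We compare $\Phi$ with the CKG sampler through two forms that do not depend on any filter. For Hermitian $X$, let $\mu_{ij}=\min(1,(E_i-E_j)^2)$ and
\begin{align}
\cD_0(X)&=\sum_{ij}p_j\,\mu_{ij}|X_{ij}|^2,\\
\cD_1(X)&=\mathbb E_a\sum_{ij}\min(p_i,p_j)\,\big|[X,C_a]_{ij}\big|^2.
\end{align}
Since $|X_{ij}|=|X_{ji}|$, the weight $p_j$ in $\cD_0$ may be replaced by $(p_i+p_j)/2$. We claim that
\begin{align}
\cD_0(X)+\cD_1(X)\lesssim\cE(X). \label{eq:claim}
\end{align}
Each term of Eq.~\eqref{eq:dirichlet} is nonnegative, so it is enough to keep a subset of the Kraus operators.

Consider the dephasing move first. We have
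\begin{align}
\int_0^1|e^{ix\nu}-1|^2dx=2-\frac{2\sin\nu}{\nu}\geq\frac14\min(1,\nu^2).
\end{align}
The Taylor remainder differs by at most $2^{1-M}\sqrt{\mu_{ij}}$ between $E_i$ and $E_j$. The triangle inequality then gives $\int_0^1|F_x(E_i)-F_x(E_j)|^2dx\geq\mu_{ij}/64$. Multiplying by $p_j|X_{ij}|^2$ and summing shows that $\cD_0\lesssim\cE$.

Next consider accepted Metropolis moves that use the first alternative of the draw. Their Kraus operators are proportional to $K_uC_aG_u$, so
\begin{align}
\mathbb E_a\sum_u\|[X,K_uC_aG_u]\|_\rho^2\lesssim\cE(X). \label{eq:accept}
\end{align}
The product rule gives
\begin{align}
K_u[X,C]G_u={}&[X,K_uCG_u]-[X,K_u]CG_u\notag\\
&-K_uC[X,G_u]. \label{eq:leibniz}
\end{align}
A positive function $f$ whose logarithm is $4$-Lipschitz obeys
\begin{align}
|f(E_i)-f(E_j)|^2\leq16\mu_{ij}\big(f(E_i)^2+f(E_j)^2\big).
\end{align}
By Lemma~\ref{lem:threshold} and Eq.~\eqref{eq:T}, this applies to $K_u$ and to $G_u$. We also have $\|G_u\rho^{1/2}\|^2\leq e^{-u}/Z$ and $\sum_ue^{-u}K_u(E_i)^2\leq3Zp_i$. It follows that
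\begin{align}
\sum_u\|[X,K_u]CG_u\|_\rho^2\leq\sum_u\frac{e^{-u}}{Z}\|[X,K_u]\|_2^2\lesssim\cD_0.
\end{align}
Similarly, $\|K_uC\|\leq1$ and $\sum_uG_u^2\leq1$ imply
\begin{align}
\sum_u\|K_uC[X,G_u]\|_\rho^2\leq\sum_u\|[X,G_u]\|_\rho^2\lesssim\cD_0.
\end{align}
For the left side of Eq.~\eqref{eq:leibniz}, the coefficient of $|[X,C]_{ij}|^2$ in $\sum_u\|K_u[X,C]G_u\|_\rho^2$ is at least
\begin{align}
\sum_u\frac{e^{-u}}{16Z}K_u(E_i)^2K_u(E_j)^2\gtrsim\min(p_i,p_j),
\end{align}
as is seen from the single term $u=\lceil\max(E_i,E_j)\rceil$. Together with Eq.~\eqref{eq:accept}, these bounds give $\cD_1\lesssim\cE+\cD_0$, which proves Eq.~\eqref{eq:claim}.

Appendix~\ref{app:ckg} shows that the Dirichlet form of the CKG sampler satisfies $\cE_{\CKG}\lesssim\cD_0+\cD_1$. For Hermitian $X$ with $\Tr\rho X=0$, we therefore have
\begin{align}
\|X\|_\rho^2&=\|\rho^{1/4}X\rho^{1/4}\|_2^2+\frac12\sum_{ij}(\sqrt{p_i}-\sqrt{p_j})^2|X_{ij}|^2\notag\\
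&\leq\cE_{\CKG}(X)/\gamma_{\CKG}+\cD_0(X)\notag\\
&\lesssim(1+1/\gamma_{\CKG})\,\cE(X).
\end{align}
This is the gap bound in part (iii). Equation~\eqref{eq:claim} also shows directly that $\gamma>0$ whenever only multiples of $\openone$ commute with all the $C_a$.

It remains to turn the gap into convergence. Write $\Phi=(\mathrm{id}+\Psi)/2$, where $\Psi$ is a channel that fixes $\rho$. For any such channel, Kadison's inequality $\Psi^\dagger(X)^2\leq\Psi^\dagger(X^2)$ gives $\|\Psi^\dagger(X)\|_\rho\leq\|X\|_\rho$. Expanding the square then yields
\begin{align}
\|\Phi^\dagger(X)\|_\rho^2\leq\|X\|_\rho^2-\cE(X)\leq(1-\gamma)\|X\|_\rho^2 \label{eq:contract}
\end{align}
when $\Tr\rho X=0$. Now take $X=O-\Tr\rho O$ with $\|O\|\leq1$, so that $\|X\|_\rho\leq1$. Then
\begin{align}
|\Tr\,O(\Phi^t(\tau)-\rho)|^2\leq\|\Phi^{\dagger t}(X)\|_2^2\leq\frac{(1-\gamma)^t}{\min_ip_i},
\end{align}
which proves Eq.~\eqref{eq:mixing}. The argument does not require $\Phi$ to be reversible.

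\section{Measuring general observables}

An ordinary measurement drives the chain out of equilibrium. After a successful threshold draw, however, any test can be repaired. If its branches are $J_\pm$, then repair with $K=K_u$ maps $K_u^2$ to $\sum_\pm K_uJ_\pm^\dagger J_\pm K_u=K_u^2$. The test need not be weak, local or compatible with $H$. For example, $O=2\ket\varphi\bra\varphi-\openone$ gives the overlap of $\rho$ with any state $\ket\varphi$ that a circuit can prepare.

The success probability $g$ of the draw depends on the energy, and we compensate for this with a waiting time. A \emph{measurement step} has two stages.
\begin{enumerate}
\item Repeat the threshold draw until it succeeds. Record the number $r$ of draws and discard $u$.
\item Draw once more. If the draw fails, output $\xi=0$. If it returns $u$, run the test to get $o=\pm1$, repair with $K_u$, and output $\xi=ro$.
\end{enumerate}
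Stage 1 with outcome $r$ maps $\rho$ to $g(\openone-g)^{r-1}\rho$. Summing over $r$ gives $\rho$, and summing with weight $r$ gives $g^{-1}\rho$. The channel $\Lambda$ of the whole step therefore fixes $\rho$, and on a thermal input
\begin{align}
\mathbb E\,\xi=\sum_u\Tr[O\,g_u\,g^{-1}\rho]=\Tr\rho O.
\end{align}
The term $u=\lceil E_i\rceil$ shows that $g(E_i)\geq1/(128e)$. Hence $\mathbb E\,\xi^2=\cO(1)$ on every input. By Eq.~\eqref{eq:cost}, the expected cost is again $\cO(B\log B)$ calls.

We now alternate $\Lambda$ and $\Phi$, starting from $\rho$, and collect outputs $\xi_0,\xi_1,\ldots$. This is the single-trajectory scheme of Refs.~\cite{JLL,CJLY}. Let $L_k$ be the Kraus operators of $\Lambda$, with outputs $\xi(k)$. Define
\begin{align}
X_0&=\sum_k\xi(k)L_k^\dagger L_k-\Tr\rho O,\\
X_t&=\Phi^\dagger(\Lambda^\dagger\Phi^\dagger)^{t-1}(X_0),\qquad t\geq1.
\end{align}
Then $\Tr\rho X_0=0$ and $\|X_0\|=\cO(1)$. The map $\Lambda^\dagger$ preserves thermal averages and does not increase $\|\cdot\|_\rho$. The Cauchy--Schwarz inequality, $\Lambda(\rho)=\rho$ and Eq.~\eqref{eq:contract} give
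\begin{align}
|\mathrm{Cov}(\xi_0,\xi_t)|&=\Big|\sum_k\xi(k)\Tr[X_tL_k\rho L_k^\dagger]\Big|\notag\\
&\leq(\mathbb E\,\xi^2)^{1/2}\|X_t\|_\rho\lesssim(1-\gamma)^{t/2}.
\end{align}
The average of $\ell$ outputs thus has mean square error $\cO(1/\gamma\ell)$.

From an arbitrary initial state $\tau$, we first make $t=\cO((N+B)/\gamma)$ updates. By Eq.~\eqref{eq:mixing}, this brings $\|\Phi^t(\tau)-\rho\|_1$ below $\min_ip_i$, so that $\Phi^t(\tau)\leq2\rho$. The mean square error is a positive linear function of the starting state, so it is at most twice its equilibrium value. Choosing $\ell=\cO(1/\gamma\epsilon^2)$ proves part (iv) and completes the proof of Theorem~\ref{thm:main}.

\section{Minimum cost of an exact update}

A \emph{black-box update} is any algorithm, with ancillas and adaptive measurements, that depends on $H$ only through calls to $U$. For a given $B$, we call it \emph{exact} if it halts with probability one and fixes $\rho$ for every $U$ in Eq.~\eqref{eq:block} with $\|E\|\leq B/2$. Doing nothing is exact, so a lower bound must assume that the update moves.

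\begin{theorem}\label{thm:lower}
Fix $\eta>0$. Suppose that an exact black-box update on one qubit takes $\ket0$ to $\ket1$ with probability at least $\eta$ when $H=0$. Then its expected number of calls is $\Omega(B\log B)$ for some encoding of $H=0$, with a constant that depends only on $\eta$. Moreover, no finite number bounds the calls made in all of its runs.
\end{theorem}

An exact update with gap $\gamma$ at $H=0$ meets the hypothesis with $\eta=\gamma/2$, because $\cE(\sigma_z)$ is twice the flip probability. Part (ii) of Theorem~\ref{thm:main} is therefore optimal among black-box updates that satisfy parts (i) and (iii).

\begin{proof}
With the system written first, consider
\begin{align}
U_\theta=\ket0\bra0\otimes\sigma_x+\ket1\bra1\otimes(\sigma_z\sin\theta+\sigma_x\cos\theta).
\end{align}
It encodes $E=\mathrm{diag}(0,B\sin\theta)$, which is admissible for $0\leq\theta\leq1/2$. On this interval, exactness requires the two flip probabilities to obey
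\begin{align}
P_{0\to1}(\theta)=e^{-B\sin\theta}P_{1\to0}(\theta)\leq e^{-B\theta/2}. \label{eq:flip}
\end{align}

We use the polynomial method \cite{Beals}. After at most $m$ calls, every amplitude is a trigonometric polynomial in $\theta$ of degree at most $m$. If the number of calls were bounded, both flip probabilities would be nonzero trigonometric polynomials. Equation~\eqref{eq:flip} would then make $e^{-B\sin\theta}$ a rational function of $e^{i\theta}$, which it is not. This proves the last assertion.

Let $Q$ be the expected number of calls at $\theta=0$ on input $\ket0$. We may assume that $Q$ is finite, and we set $m=\lfloor2Q/\eta\rfloor+1$. Let $P(\theta)$ be the probability of halting within $m$ calls with output $\ket1$. Then $q(e^{i\theta})=e^{2im\theta}P(\theta)$ defines a polynomial of degree at most $4m$. Since $U_\theta$ is unitary for all real $\theta$, we have $|q|\leq1$ on the unit disc. Markov's inequality gives $q(1)\geq\eta/2$. Bernstein's inequality gives $|q'|\leq4m$ on the disc, so
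\begin{align}
|q(1-\delta)|\geq\eta/4,\qquad\delta=\eta/(16m).
\end{align}

The function $\ln|q|$ is subharmonic and nonpositive. The Poisson kernel at the point $1-\delta$ is at least $\delta/(\delta^2+\theta^2)$. Using $P\leq P_{0\to1}$ and Eq.~\eqref{eq:flip}, we find
\begin{align}
\ln\frac4\eta&\geq\frac1{2\pi}\int_0^{1/2}\frac{\delta}{\delta^2+\theta^2}\,\frac{B\theta}2\,d\theta\notag\\
&=\frac{B\delta}{8\pi}\ln\Big(1+\frac1{4\delta^2}\Big)\geq\frac{B\delta}{8\pi}\ln\frac1\delta.
\end{align}
As $\delta\leq1/16$, this first gives $1/\delta=\Omega(B)$. Substituting into the logarithm gives $1/\delta=\Omega(B\log B)$, and hence $Q=\Omega(B\log B)$.
\end{proof}

\section{Comparison with earlier methods}

In the general scheme of Ref.~\cite{Tan}, each term is shifted by $2n_c|h_b|$, where $n_c$ is the cutoff. The mean order of the untruncated series is then at least $(2n_c-1)\beta\lambda$, which exceeds $n_c$ when $\beta\lambda>1$. This is the inconsistency found in Ref.~\cite{Ng}. Equation~\eqref{eq:series} avoids it because the term labels $b$ are summed coherently inside $U$. All factors in a string then commute, and a fixed shift is enough.

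The linear cost in Ref.~\cite{Tan} is also the cost of a weight estimate with fixed additive precision, whereas a Metropolis ratio needs relative precision. The difference matters even for $H=-\sum_i\sigma_x^{(i)}$ in the $z$ basis. A string of factors $(\openone+\sigma_x^{(i)})/2$ that touches $k$ sites has amplitude $2^{-k}$. In equilibrium, each site is touched independently with probability $\tanh\beta$. Typical amplitudes are thus exponentially small in $N$. Theorem~\ref{thm:main} counts the complete update, including rejections.

The samplers of Refs.~\cite{CKG,DLL,GCDK} use $B\,\mathrm{polylog}(B/\epsilon)$ calls for a step with error $\epsilon$. Ours uses $\cO(B\log B)$ calls and has no error. Preparing $\rho$ to trace distance $\epsilon$ then takes an expected
\begin{align}
\cO\big(\gamma^{-1}[N+B+\log(1/\epsilon)]\,B\log B\big)
\end{align}
calls, so the precision enters only through the length of the run. One could also try to make an approximate sampler exact by a rare brute-force correction, as is done classically \cite{Goebel}. This calls for an exponentially small $\epsilon$, which turns the precision factors into powers of $N$. A lower bound linear in $\beta$ was given in Ref.~\cite{CKBG}. Theorem~\ref{thm:lower} shows that exact updates need a further logarithm.

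Moussa's algorithms \cite{Moussa} are the closest in structure to ours. They combine imprecise Gaussian energy measurements with a repeat-until-success repair, and their cost depends on the allowed bias. The measurements of Refs.~\cite{CJLY,CG} handle general observables, but they are implemented approximately and have inverse polylogarithmic strength. Ours is exact and has constant variance per step.

Our results have three limitations. The running time is bounded in expectation, and Theorem~\ref{thm:lower} excludes a fixed bound. The constants are large, and we have not tried to reduce them. Finally, optimality refers to calls. Each call is accompanied by $\cO(B)$ gates and by reflections on the ancillas. For a lattice model at fixed temperature, an update thus uses $N^2\,\mathrm{polylog}\,N$ gates on average. Approximate samplers that exploit locality need fewer gates \cite{CKG}, and our lower bound does not apply to algorithms that use such structure.

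\section{Example}

Consider the frustrated open Heisenberg chain with even $N$,
\begin{align}
H=J_1\sum_i\vec\sigma^{(i)}\!\cdot\vec\sigma^{(i+1)}+J_2\sum_i\vec\sigma^{(i)}\!\cdot\vec\sigma^{(i+2)},
\end{align}
with fixed $J_1,J_2,\beta>0$. Its terms do not commute, and classical SSE in the $z$ basis has a sign problem. Here $\lambda\leq3N(J_1+J_2)$, so $B=\cO(N)$. We group the spins into pairs, which gives a nearest-neighbor chain, and take the $C_a$ to be the Pauli strings on a single pair.

Bergamaschi and Chen \cite{BC} proved the following for open chains with local dimension $2^q$ and nearest-neighbor terms of norm at most one. The CKG generator, summed over all single-site Pauli jumps, has a gap bounded below by a positive function of $\beta$ and $q$ alone. After rescaling $H$ and averaging over the $\cO(N)$ jumps, this gives $\gamma_{\CKG}=\Omega(1/N)$.

Theorem~\ref{thm:main} now shows that the exact chain has $\gamma=\Omega(1/N)$ at every fixed temperature. Any observable with a test is estimated to root mean square error $\epsilon$ using an expected $\cO((N+\epsilon^{-2})N^2\log N)$ calls. Specialized approximate algorithms are faster in one dimension. The example shows how a known gap bound becomes an unconditional guarantee for the exact method.

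\section{Conclusion}

We have constructed a sign-free Monte Carlo update that fixes the thermal state of any Hamiltonian exactly. A series expansion converts the thermal state into the square of a polynomial filter. Rejected moves and measurements of general observables can then be repaired with no error. The expected cost is $\cO(B\log B)$ calls, which is optimal for exact black-box updates, and the gap is within a constant of that of the CKG sampler or larger.

The gap can still be exponentially small for hard Hamiltonians, so there is no conflict with the NP hardness of the general sign problem \cite{Troyer}. It remains open whether lattice Hamiltonians with noncommuting terms admit an exact update whose expected gate count is independent of the system size.

\appendix

\section{Polynomial filters}\label{app:poly}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Let $W=(2\ket0\bra0-\openone)U$. Equation~\eqref{eq:block} implies
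\begin{align}
\tfrac12(W+W^\dagger)\ket0\ket\psi=\ket0\,(E/B)\ket\psi. \label{eq:walk}
\end{align}
For $j\geq1$, set $a_j(z)=z^dF_j(B(z+z^{-1})/2)$, which is a polynomial of degree at most $2d$. By the Fej\'er--Riesz theorem, there is a polynomial $a_0$ of degree at most $2d$ such that $\vec a(z)=(a_0,\ldots,a_m)$ is a unit vector whenever $|z|=1$.

If $\vec a$ has positive degree, its constant norm forces its constant and leading coefficient vectors to be orthogonal. Let $P$ project onto the leading one. Then $(z^{-1}P+\openone-P)\vec a(z)$ is a polynomial unit vector of lower degree. By induction,
\begin{align}
\vec a(z)=\prod_k(zP_k+\openone-P_k)\,\vec v,
\end{align}
with at most $2d$ factors and a constant unit vector $\vec v$.

Replacing $z$ by $W$ makes each factor a controlled $W$, which takes one call, one reflection and $\cO(m)$ further gates. We prepare $\vec v$ in a register of dimension $m+1$, apply these factors and $W^{-d}$, and measure that register. By Eq.~\eqref{eq:walk}, outcome $j\geq1$ leaves $\ket j\ket0F_j(E)\ket\psi$.
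\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
We smooth $\phi_u$ with a product kernel of the kind used by Ingham \cite{Ingham}. Choose $D=2^k$ with $110B\leq D<220B$, and let
\begin{align}
\psi(s)=\prod_{j=0}^k\big[\cos^2(2^{j-1}s)\big]^{2^{k-j}}.
\end{align}
This is an even, nonnegative trigonometric polynomial of degree $(k+1)D=\cO(B\log B)$.

If $\pi2^{-j-1}<|s|\leq\pi2^{-j}$ with $0\leq j\leq k$, the $j$th bracket is at most $1/2$, and so $\psi(s)\leq2^{-D|s|/\pi}$. Including the remaining interval $|s|\leq\pi/2D$, we get $\psi(s)\leq\sqrt2\,e^{-D|s|/5}$ on $[-\pi,\pi]$. On the other hand, $\cos^2y\geq1-y^2$ gives $\psi(s)\geq1-D^2s^2/2$, so that $\int_{-\pi}^\pi\psi\geq5/(3D)$. The normalized kernel $w=\psi/\int\psi$ therefore obeys $w(s)\leq De^{-D|s|/5}$, and
\begin{align}
\int_{-\pi}^\pi w(s)e^{2B|s|}ds\leq1+2D\Big(\frac1{D/5-2B}-\frac5D\Big)\leq2.
\end{align}
Jensen's inequality then gives $\int w(s)e^{-2B|s|}ds\geq1/2$.

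We define
\begin{align}
K_u(B\cos\theta)=\frac12\int_{-\pi}^\pi w(s)\,\phi_u\big(B\cos(\theta-s)\big)\,ds.
\end{align}
The right side is an even trigonometric polynomial of degree at most $(k+1)D$, so $K_u$ is a polynomial of at most that degree. The function $\ln\phi_u(B\cos\theta)$ is $2B$-Lipschitz in $\theta$. The two bounds on $w$ thus give $\phi_u/4\leq K_u\leq\phi_u$. Averaging with a positive kernel preserves the Lipschitz constant of the logarithm. For $|y|\leq B/2$ we have $|d\theta/dy|\leq2/(\sqrt3B)$, so $\ln K_u$ has Lipschitz constant at most $4/\sqrt3<3$ there.
\end{proof}

\section{Amplitude amplification}\label{app:aa}

We prove Eqs.~\eqref{eq:kraus} and \eqref{eq:aa}, using the randomized schedule of Ref.~\cite{BBHT}. Let $A$ be the unitary that applies $V^\dagger$, runs the filter circuit for $K$ on fresh ancillas, and rotates one more fresh qubit so that its amplitude on $\ket0$ is $1/2$. Let $\Pi_{\rm in}$ project onto the range of $\Pi$ with all fresh qubits in $\ket0$. Let $\Pi_{\rm out}$ require that the ancillas of $V$ and the extra qubit are in $\ket0$, and that the filter ancillas are in their success state. Then $\Pi_{\rm out}A\Pi_{\rm in}=S/2$, and
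\begin{align}
A\ket{v_i}=\sin\theta_i\ket{w_i}+\cos\theta_i\ket{w_i^\perp},
\end{align}
where $\sin\theta_i=s_i/2$ and $\Pi_{\rm out}\ket{w_i^\perp}=0$.

Since $A\Pi_{\rm in}A^\dagger\ket{w_i}=\sin\theta_i\,A\ket{v_i}$, the plane spanned by $\ket{w_i}$ and $\ket{w_i^\perp}$ is invariant under both reflections in
\begin{align}
\Gamma=A(2\Pi_{\rm in}-\openone)A^\dagger(\openone-2\Pi_{\rm out}).
\end{align}
On this plane, $\Gamma$ is a rotation by $2\theta_i$.

The procedure applies $A$ and measures $\Pi_{\rm out}$. If that fails, it continues in rounds $r=1,2,\ldots$ until the measurement succeeds. In round $r$, it chooses $m$ uniformly from $\{1,\ldots,m_r\}$ with $m_r=\lceil(5/4)^r\rceil$, applies $\Gamma^m$ and measures $\Pi_{\rm out}$ again. The input is never prepared anew. A failed round multiplies $\ket{w_i^\perp}$ by $\cos2m\theta_i$, and a successful round maps it to $\sin(2m\theta_i)\ket{w_i}$. The amplitude of a record is therefore a real function of $s_i$ alone, which is Eq.~\eqref{eq:kraus}.

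The number $f_\omega(s)^2$ is the probability of record $\omega$ for singular value $s$. Once reached, round $r$ succeeds with probability
\begin{align}
\frac1{m_r}\sum_{m=1}^{m_r}\sin^22m\theta\geq\frac12-\frac1{2m_r\sin2\theta}.
\end{align}
As $\sin2\theta\geq s/2$, this is at least $1/4$ when $m_r\geq4/s$. The procedure thus halts with probability one. The rounds before that point cost $\cO(1/s)$ in total. The later ones have expected cost $\cO(1/s)\sum_{j\geq0}(5/4)^j(3/4)^j=\cO(1/s)$. This proves Eq.~\eqref{eq:aa}.

\section{Dirichlet form of the CKG sampler}\label{app:ckg}

We measure time in units of $\beta$ and write $X(z)=e^{izE}Xe^{-izE}$. Let $f(s)=(2\Delta^2/\pi)^{1/4}e^{-\Delta^2s^2}$. The standard energy width is $\Delta=1$, and any other fixed width changes only the constants below. Define
\begin{align}
\hat C(\omega,t)=\frac1{\sqrt{2\pi}}\int f(s)e^{-i\omega s}C(s+t)\,ds,
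\end{align}
and let $\|X\|_*=\|\rho^{1/4}X\rho^{1/4}\|_2$.

We use the following formula from Section X of Ref.~\cite{CR}, which builds on Lemma C.2 of Ref.~\cite{RFA}. The CKG generator with Metropolis weight $e^{-\max(\omega+\Delta^2/2,0)}$, averaged over the jumps $C_a$, has Dirichlet form
\begin{align}
\cE_{\CKG}(X)=\mathbb E_a\!\iint\frac{h(\omega)\,\|[\hat C_a(\omega,t),X]\|_*^2}{\cosh2\pi t}\,d\omega\,dt,
\end{align}
where $h(\omega)=e^{-\Delta^2/8}e^{-|\omega|/2}$. Its spectral gap $\gamma_{\CKG}$ is the minimum of $\cE_{\CKG}(X)/\|X\|_*^2$ over $X\neq0$ with $\Tr\rho X=0$.

We show that $\cE_{\CKG}\lesssim\cD_0+\cD_1$ for Hermitian $X$. Fix $C=C_a$, and let $\Sigma=[C,X]$ and $Y_z=X-X(z)$. For real $r$, we have $[C(r),X]=\Sigma(r)+[C(r),Y_r]$. Therefore
\begin{align}
[\hat C(\omega,t),X]&=\hat\Sigma(\omega,t)+R(\omega,t)-R(-\omega,t)^\dagger, \label{eq:split}\\
R(\omega,t)&=\frac1{\sqrt{2\pi}}\int f(s)e^{-i\omega s}C(s+t)Y_{s+t}\,ds.
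\end{align}

Consider the first term, and write $\nu=E_i-E_j$. Its matrix elements have modulus $\hat f(\omega-\nu)|\Sigma_{ij}|$, where $\hat f^2$ is the centered normal density of variance $\Delta^2$. From $|\omega|\geq|\nu|-|\omega-\nu|$ we get $\int h(\omega)\hat f(\omega-\nu)^2d\omega\leq2e^{-|\nu|/2}$. Since $\sqrt{p_ip_j}\,e^{-|\nu|/2}=\min(p_i,p_j)$,
\begin{align}
\int h(\omega)\|\hat\Sigma(\omega,t)\|_*^2\,d\omega\leq2\sum_{ij}\min(p_i,p_j)|\Sigma_{ij}|^2. \label{eq:first}
\end{align}

For the second term, we use $\rho^{1/4}C(r)=C(r+i/4)\rho^{1/4}$ and shift the contour by $s\to s-i/4$. This is allowed because the integrand is entire and has Gaussian decay. We obtain
\begin{align}
\rho^{1/4}R(\omega,t)\rho^{1/4}={}&\frac{e^{-\omega/4}}{\sqrt{2\pi}}\int f(s-\tfrac i4)\,e^{-i\omega s}\,C(s+t)\notag\\
&\times\rho^{1/4}Y_{s+t-i/4}\,\rho^{1/4}\,ds.
\end{align}
Now $h(\omega)e^{-\omega/2}\leq e^{-\Delta^2/8}$ and $|f(s-i/4)|^2=e^{\Delta^2/8}f(s)^2$. Since $C(s+t)$ is unitary, Plancherel's theorem gives
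\begin{align}
\int h(\omega)\|R(\omega,t)\|_*^2\,d\omega\leq\int f(s)^2\|Y_{s+t-i/4}\|_*^2\,ds. \label{eq:second}
\end{align}
The matrix elements of $\rho^{1/4}Y_{r-i/4}\rho^{1/4}$ are
\begin{align}
X_{ij}\big[(p_ip_j)^{1/4}-e^{ir\nu}p_j^{1/2}\big].
\end{align}
Adding and subtracting $p_j^{1/2}$ bounds the modulus of the bracket by $(3+|r|)\sqrt{\mu_{ij}\max(p_i,p_j)}$. Hence
\begin{align}
\|Y_{r-i/4}\|_*^2\leq2(3+|r|)^2\cD_0(X). \label{eq:third}
\end{align}

The last term of Eq.~\eqref{eq:split} obeys the same bound, because $h$ is even and $\|R^\dagger\|_*=\|R\|_*$. The weights $f(s)^2$ and $1/\cosh2\pi t$ have finite second moments. Integrating Eqs.~\eqref{eq:first} and \eqref{eq:second} against $1/\cosh2\pi t$, using Eq.~\eqref{eq:third} and averaging over $a$, we conclude that $\cE_{\CKG}\lesssim\cD_0+\cD_1$.

\end{document}
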